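# Symplectic classification of integrable systems with non-degenerate singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find a complete set of symplectic invariants for smooth integrable systems of a given Liouville type whose singularities are non-degenerate and have normal crossings, in any number of degrees of freedom. We also prove that simple systems are determined by their actions, and that simplicity cannot be dropped even near a single saddle-saddle point.

## 1 Introduction

The problem of classifying integrable systems up to fiber-preserving symplectomorphisms goes back to the action-angle theorem. It was solved by Duistermaat [8] for regular fibrations and by Delzant [6] for toric ones. The topology of non-degenerate singularities is well understood [1, 23]. Their symplectic classification is known only in special cases, and the remaining ones, above all those with hyperbolic components, are discussed in the surveys [4, 5, 20]. Bolsinov, Guglielmi and Kudryavtseva [2] proposed that, under natural assumptions, the action variables should be the only symplectic invariants.

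Two systems are *Liouville equivalent* if a diffeomorphism takes the fibers of one to the fibers of the other. We regard the Liouville type as given and consider two problems:

1. Find a complete set of symplectic invariants for systems with non-degenerate singularities.
2. Decide whether the actions alone form such a set.

For one degree of freedom both were solved by Dufour, Molino and Toulet [7], see also [11, 12]. For two degrees of freedom, focus-focus fibers were classified in [21, 18], semitoric systems in [19], and parabolic orbits in [2, 13]. Zung [24] classified systems globally when their semi-local models are already known to be isomorphic. The closest work is that of Dullin and Vũ Ngọc [9], who constructed invariants of saddle-saddle fibers. Real-analytic singularities, which have no flat invariants, are studied in [14], and we understand that Kudryavtseva has announced a symplectic classification of the structurally stable ones. To our knowledge, no completeness theorem was available in the smooth category for a fiber with two or more hyperbolic components.

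The first problem is solved in Theorem 3.5, under a normal crossing condition on the bifurcation diagram. The invariants are *residues* at singular points and *formal periods* over cycles of the fibers. The second is answered by Theorem 4.3 and Example 4.2: actions suffice for simple systems, globally and for all Williamson types, but not for all saddle-saddle singularities with one equilibrium.

Our method comes from Kirillov's classification of Morse functions on surfaces by measured Reeb graphs [12]. There the asymptotics of the measure fixes each local normal form up to a flat function, and the flat function is absorbed. The local maps are then carried along the levels by the time of the Hamiltonian flow and glued with cut-off functions. We follow this plan with actions in place of the measure. The shift formula (2) is classical [8], and cocycles of first integrals appear in [7, 21, 24]. The new steps are the extension over the bifurcation diagram in Lemma 3.7 and the passage from regular to singular fibers in Lemmas 4.4 and 4.5.

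Section 2 treats the local problem and Section 3 the global one. Section 4 is devoted to simple systems, and Section 5 lists what remains open.

## 2 Local classification

### 2.1 Preliminaries

Let $(M,\omega)$ be a connected symplectic $2n$-manifold. Let $F=(F_1,\dots,F_n)$ be a smooth proper map from $M$ to an open subset of $\mathbb R^n$, with Poisson commuting components. A *fiber* is a connected component of a level of $F$. It is *regular* if $dF$ has rank $n$ on it. Our convention is $i_{X_f}\omega=df$. A small saturated neighbourhood of a fiber is again such a system, so all results apply to germs along a fiber.

The local models are products of the following *blocks*, each with the form $\operatorname{Re}(dx\wedge dy)$.

| Block | Coordinates | Integral $q_i$ | Flows |
|---|---|---|---|
| regular | $x,y\in\mathbb R$ | $y$ | $(x+t,y)$ |
| elliptic | $x,y\in\mathbb R$ | $(x^2+y^2)/2$ | rotation |
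| hyperbolic | $x,y\in\mathbb R$ | $xy$ | $(e^tx,e^{-t}y)$ |
| focus-focus | $x,y\in\mathbb C$ | $xy$ | $(e^tx,e^{-t}y)$ and $(e^{-\sqrt{-1}\,t}x,e^{\sqrt{-1}\,t}y)$ |

The last three are *singular*, and the last two are called *saddle blocks*. The integrals form a map $q$ to $\mathbb R^n$. Its real components have $n$ commuting Hamiltonian fields, denoted by the letter $Y$. We write $Y_i$ for the field of $\operatorname{Re}q_i$.

**Definition 2.1.** The system is *non-degenerate* if every point is the centre of a symplectic chart which is a product of blocks and in which $dF=A\,dq$ for a smooth invertible matrix $A$.

By Eliasson's theorem [10, 17] this agrees with the usual condition on the Hessians. We use only the normal form, and assume it from now on. A *box* is a small product of sets $\{|x_i|,|y_i|<\varepsilon\}$ in such a chart, with discs in the elliptic blocks. At any other point of a box one gets a chart by keeping the singular blocks that vanish there and straightening the rest.

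A form *vanishes along the fibers* if it is zero on $\ker dF$ at every regular point. Since regular fibers fill a dense set, it is enough to check this on them. We call:

- a smooth function $f$ a *first integral* if $df$ vanishes along the fibers;
- a 1-form $\beta$ *fiberwise closed* if $d\beta$ vanishes along the fibers;
- a smooth function $u$ a *primitive* of $\beta$ if $\beta-du$ vanishes along the fibers.

**Lemma 2.2.** *A 1-form that vanishes along the fibers equals $\sum\tau_j\,dF_j$ for unique smooth functions $\tau_j$.*

*Proof.* Uniqueness holds on the dense set of regular points, so the claim is local. It suffices to divide each block component of the form by $dq_i$. This is clear in a regular block. In a singular block write the component as $\operatorname{Re}(a\,dx+b\,dy)$. The hypothesis reads $ax=by$ in a saddle block and $ay=bx$ in an elliptic one.

Every smooth relation between $x$ and $y$ is a multiple of the trivial one. For real $x,y$ this is Hadamard's lemma. For complex $x,y$ it follows from the flatness of the ring of smooth germs over the ring of real-analytic germs [15]. Hence the component is $\operatorname{Re}(\tau\,dq_i)$ with $\tau$ smooth. ∎

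Thus a first integral satisfies $df=\sum\partial_jf\,dF_j$, and the $\partial_jf$ are again first integrals. We say that $f$ is *flat* at a point if all iterated derivatives $\partial^\nu f$, including $f$ itself, vanish there. All ordinary derivatives of $f$ then vanish at that point too.

For a choice $\sigma$ of signs in the hyperbolic blocks of a box $U$, the set $U_\sigma=\{\sigma_ix_i\ge0\}\subset U$ is called a *branch*.

**Lemma 2.3.** *Let $U$ be a sufficiently small box centred at $p$.*

(i) *On $U_\sigma$ we have $F=\lambda_\sigma\circ q$, where $\lambda_\sigma$ is a diffeomorphism onto its image. The levels of $F$ in $U_\sigma$ are connected, and first integrals are constant on them.*

(ii) *For each first integral $f$ there is a smooth $g$ such that $\partial^\nu f=(\partial^\nu g)\circ F$ for all $\nu$, on the part of $U_\sigma$ where $F$ is close to $F(p)$.*

*Proof.* Each level $U_\sigma\cap\{q=r\}$ is connected and consists of finitely many connected pieces of orbits. So a first integral is constant on it. To see that the value is smooth in $r$, evaluate it at $(0,r_i)$ in regular blocks, at $(\sigma_i\varepsilon/2,\,2\sigma_ir_i/\varepsilon)$ in saddle blocks, and at $(\sqrt{2r_i},0)$ in elliptic blocks. Here $\sigma_i=1$ for focus-focus blocks, and the elliptic case uses Whitney's theorem on even functions [22].

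Applied to $F$, this gives $\lambda_\sigma$ with $D\lambda_\sigma(0)=A(p)$. Shrinking the box proves (i). Statement (ii) holds at regular points of the branch, hence everywhere on it by continuity. ∎

### 2.2 Residues

We need the singular Poincaré lemma of Miranda and Vũ Ngọc.

**Theorem 2.4** ([16]). *Let $Y,Y'$ range over the fields of the singular blocks, the other coordinates being parameters. If smooth germs $g_Y$ satisfy $Yg_{Y'}=Y'g_Y$, then there are smooth germs $u$ and $f_Y$ with $g_Y=Yu+f_Y$ and $Y'f_Y=0$.*

Let $\beta$ be fiberwise closed. The functions $g_Y=\beta(Y)$ satisfy these relations for all $n$ fields. After subtracting an exact form, found by integration in the regular coordinates $x_i$, we may assume that $g_Y=0$ for the regular blocks. The other $g_Y$ then do not depend on these $x_i$, and we apply Theorem 2.4. In a smaller box this gives

$$\beta(Y)=Yu+f_Y,\tag{1}$$

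where the $f_Y$ are first integrals, equal to zero for regular blocks. Put $f_i=f_{Y_i}$.

**Definition 2.5.** The *residues* of $\beta$ are the functions $f_Y$ for the fields $Y$ with periodic flow, together with the restrictions of all $\partial^\nu f_i$ to $\{q_i=0\}$ for the saddle blocks $i$.

**Theorem 2.6.** *A fiberwise closed form has a primitive near the centre of a box if and only if its residues vanish near that point.*

In particular, the vanishing of the residues does not depend on the chart or on $u$. The proof rests on a computation that will be used again in Section 4.

Fix a saddle block $i$. Let $p'$ be a point of the box where this block is zero and all other blocks are at regular points. Fix a small $\delta>0$ and $\delta'=\pm\delta$. For $r$ near $q(p')$ define points $P(r)$ and $P'(r)$ whose $i$-th blocks are

$$(\delta,\ r_i/\delta)\qquad\text{and}\qquad(r_i/\delta',\ \delta').$$

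Their other blocks are given by one and the same smooth section of $q$ through $p'$.

Call $r$ *allowed* if $r_i/\delta'>0$ in the hyperbolic case, or $r_i\ne0$ in the focus-focus case. For allowed $r$, the *corner path* joins $P'(r)$ to $P(r)$ inside a fiber. In the focus-focus case it first follows the periodic flow until $x_i>0$. It then follows $Y_i$ for the time $\log(\delta^2/|r_i|)$.

**Lemma 2.7.** *Suppose that $f_Y=0$ for all periodic $Y$, and that the integral of $\beta$ over the corner path agrees, for allowed $r$, with a function smooth near $q(p')$. Then $f_i$ is flat at $p'$. If this holds for a dense set of such points $p'$, then $f_i$ is flat on $\{q_i=0\}$.*

*Proof.* By (1) the integral equals

$$u(P(r))-u(P'(r))+f_i(P(r))\log(\delta^2/|r_i|).$$

So $f_i(P(r))\log|r_i|$ agrees with a smooth function on each allowed ray in the variable $r_i$. A non-zero Taylor coefficient of $f_i\circ P$ on such a ray would produce a leading term $t^m\log t$, which no smooth function has. Hence $f_i\circ P$ is flat along $r_i=0$.

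The map $F\circ P$ is a local diffeomorphism, so $f_i$ is flat at $P(q(p'))$. The functions $\partial^\nu f_i$ are continuous, and on $\{q_i=0\}$ they do not change when the $i$-th block is replaced by zero. Both claims follow. ∎

*Proof of Theorem 2.6.* Suppose that $\beta$ has a primitive. Integrating (1) over the circles of a periodic field gives $f_Y=0$, and Lemma 2.7 applies to every saddle block.

Conversely, if the residues vanish, take

$$u+\tfrac12\sum_{i\text{ saddle}}f_i\log|x_i/y_i|.$$

This function is smooth because $f_i$ is flat on $\{x_iy_i=0\}$. The function $\frac12\log|x_i/y_i|$ has derivative $1$ along $Y_i$ and $0$ along the other fields. By (1) we have obtained a primitive. ∎

## 3 Global classification

### 3.1 Walls and sheets

**Definition 3.1.** A fiber $N$ has *normal crossings* if there are coordinates $s$ on the target, centred at $F(N)$, and pairwise disjoint sets $J\subset\{1,\dots,n\}$ with the following property. Each point of $N$ is the centre of a box in which, for every singular block $i$,

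$$\{q_i=0\}=\{F_j=0\text{ for all }j\in J\}$$

for one of the sets $J$. Here $F$ is written in the coordinates $s$, and $|J|=2$ for focus-focus blocks, $|J|=1$ otherwise. The subspaces $\{s_j=0,\ j\in J\}$ that occur are the *walls* of $N$. The system has normal crossings if all its fibers do.

This is a version of Zung's non-splitting condition [23] which also allows transversal crossings in the bifurcation diagram. It holds for almost direct products. For $n=2$ it holds at every fiber whose singular blocks are hyperbolic and whose bifurcation diagram consists of two transversal curves. Near $N$ we always use coordinates and boxes as in the definition. They serve for the nearby fibers as well.

Let $\Sigma_J\subset N$ be the closed set where $dF_j=0$ for all $j\in J$. In a box it is the part of $N$ where the block with wall $J$ is zero, and it is empty if there is no such block.

The points of $\Sigma_J$ where this block is elliptic form an open and closed subset of $N$. So each wall has a definite type, and an elliptic wall occurs at every point of $N$. We choose signs so that $F_j\ge0$ near $N$ for the elliptic walls, and call $s$ *admissible* if it satisfies these inequalities.

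Let $Q$ be a small cube centred at $0$. Its *faces* are the subsets on which the signs $+,-,0$ of all the coordinates are fixed.

**Lemma 3.2.** *Let $U$ be a box centred on $N$, and let $Q$ be small enough. Every branch of $U$ meets $F^{-1}(s)$ for all admissible $s\in Q$. For an admissible face $Z$, the components of $U\cap F^{-1}(Z)$ are labelled by the signs of $x_i$ in those hyperbolic blocks whose wall does not contain $Z$. Each component meets each level over $Z$ in a non-empty connected set.*

We call these components the *sheets* of $U$ over $Z$.

*Proof.* Each $\lambda_\sigma$ takes $\{q_i=0\}$ to the corresponding wall, which gives the first claim. By Lemma 2.3, the level over $s$ in each branch is connected. Two such levels meet exactly when $q_i=0$ on them for every $i$ at which their signs differ. This means that $s$ lies on the walls of these blocks. Finally, $Z$ is convex and each branch contains a continuous section over it. ∎

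### 3.2 Formal periods

Let $\beta$ be a fiberwise closed form with zero residues. Cover $M$ by open sets $U_a$ with primitives $u_a$. The differences $c_{ab}=u_a-u_b$ are first integrals, so each $\partial^\nu c_{ab}$ is locally constant on every fiber.

**Definition 3.3.** The *formal periods* of $\beta$ on a fiber $N$ are the Čech classes

$$\Pi_\nu(\beta,N)=[\partial^\nu c_{ab}|_N]\in H^1(N;\mathbb R).$$

They do not depend on the cover or on the primitives. Their simultaneous vanishing does not depend on the coordinates on the target. On a regular fiber they are the ordinary periods of $\beta$ and their derivatives. Recall that a Čech 1-cocycle with zero class is already a coboundary on the cover where it is defined.

### 3.3 Classification up to a symplectomorphism

**Definition 3.4.** A symplectic form on $M$ is *compatible* with $F$ if it vanishes along the fibers. Two compatible forms $\omega_0,\omega_1$ are *v-equivalent* if $\Phi^*\omega_1=\omega_0$ for a diffeomorphism $\Phi$ that is smoothly homotopic to the identity through maps preserving each fiber.

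Any integrable system that is Liouville equivalent to ours defines, by pull-back, a compatible form on $M$.

**Theorem 3.5.** *Let $(M,\omega,F)$ be a non-degenerate system with normal crossings, and let $\omega_0,\omega_1$ be compatible with $F$. The following conditions are equivalent:*

(a) *$\omega_0$ and $\omega_1$ are v-equivalent;*

(b) *$\omega_0-\omega_1=d\beta$ for a form $\beta$ whose residues and formal periods all vanish.*

*Consequently, an integrable system $(M',\omega',F')$ is fiberwise symplectomorphic to $(M,\omega,F)$ if and only if some Liouville equivalence $h\colon M\to M'$ makes the pair $\omega,h^*\omega'$ satisfy* (b).

**Remark.** The residues and the classes $\Pi_\nu$ with $\nu\neq0$ depend only on $\omega_0-\omega_1$. Changing $\beta$ changes $\Pi_0$ by the restriction of a class in $H^1(M;\mathbb R)$.

At a given fiber $N$, the formal periods of order at least two are unconstrained. Indeed, let closed forms $\alpha_k$ near $N$ span $H^1(N;\mathbb R)$, and put $\beta=\sum g_k(F)\alpha_k$ with $dg_k(0)=0$. Then $\omega+d\beta$ is a compatible symplectic form near $N$. The formal periods of $\beta$ are the Taylor coefficients of $\sum g_k[\alpha_k]$, and these are arbitrary by Borel's lemma.

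We first prove two lemmas.

**Lemma 3.6.** *Compatible forms $\omega_0,\omega_1$ are v-equivalent if and only if $\omega_0-\omega_1=d\gamma$ for some $\gamma$ vanishing along the fibers.*

*Proof.* Given a homotopy $\Phi_t$ as in Definition 3.4, take

$$\gamma(v)=\int_0^1\omega_1(\partial_t\Phi_t,\,D\Phi_t\,v)\,dt.$$

By the homotopy formula, $d\gamma=\omega_0-\omega_1$. The form $\gamma$ vanishes on regular fibers because they are Lagrangian.

Conversely, write $\gamma=\sum\tau_jdF_j$ by Lemma 2.2. The $\omega_1$-Hamiltonian fields $X_j$ of the $F_j$ commute. As $F$ is proper, they generate an action $\varphi$ of $\mathbb R^n$. Put $\Phi(p)=\varphi^{\tau(p)}(p)$. Then

$$D\Phi\,v=D\varphi^{\tau(p)}\Bigl(v+\sum d\tau_j(v)X_j\Bigr),$$

and therefore

$$\Phi^*\omega_1=\omega_1+\sum d\tau_j\wedge dF_j=\omega_0.\tag{2}$$

So $\Phi$ is a local diffeomorphism. It is proper because $F\circ\Phi=F$, hence it is a covering. The maps $p\mapsto\varphi^{t\tau(p)}(p)$ join it to the identity, so the covering has degree one. ∎

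**Lemma 3.7.** *If the residues and formal periods of $\beta$ vanish, then $\beta$ has a primitive near each fiber $N$.*

*Proof.* Cover $N$ by finitely many boxes $U_a$ centred on $N$ and carrying primitives $u_a$. Choose open sets $U'_a\Subset U_a$ that still cover $N$. Cover each compact set $N\cap\overline{U'_a}\cap\overline{U'_b}$ by finitely many boxes $W\subset U_a\cap U_b$ centred on $N$.

We work over a cube $Q$, which will be shrunk finitely many times. By properness we may assume that, over $Q$, the set $\bigcup U'_a$ is a union of fibers and the boxes $W$ cover the overlaps $U'_a\cap U'_b$. It is then enough to change the $u_a$ by first integrals so that $c_{ab}=0$ on every $W$.

Order the admissible faces of $Q$ by increasing dimension. Let $Z$ be a face, and suppose that on every $W$ the function $c_{ab}$ is flat over all earlier faces. We will make it flat over $Z$ as well.

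Form a finite graph. Its vertices are the sheets of the boxes $U_a$ over $Z$. Its edges are the sheets of the boxes $W$, and each edge joins the sheets of $U_a$ and $U_b$ that contain it. For an edge $e$, apply Lemma 2.3 to a branch of $W$ that meets it. This gives a smooth function $g_e$ on $Q$ with

$$\partial^\nu c_{ab}=(\partial^\nu g_e)\circ F\quad\text{on the sheet }e.$$

The branch maps onto all admissible points. Hence the inductive hypothesis says that $g_e$ is flat on $\overline Z\setminus Z$.

The formal periods vanish on the fibers over each $s\in Z$. By Lemma 3.2, for every $\nu$ the cochain $e\mapsto\partial^\nu g_e(s)$ is then a coboundary on the graph. Choose a rooted spanning forest. For a vertex $v$, let $g_v$ be the signed sum of the $g_e$ along the path from the root to $v$. Then $g_v$ is flat on $\overline Z\setminus Z$. Moreover, for every edge $e$ with ends $v\subset U_a$ and $v'\subset U_b$, the function $g_v-g_{v'}-g_e$ is flat on $Z$.

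Write $s=(s',s'')$ so that $Z=O\times\{0\}$, where $O$ is an open orthant. Restrict the Taylor coefficients of $g_v$ in $s''$ to $O$ and extend them by zero. They remain smooth in $s'$. Borel's lemma with parameters gives a smooth function $\tilde g_v$ that has the same jets as $g_v$ on $Z$ and vanishes for $s'\notin O$.

Let $\Omega_v\subset U_a$ be the open set where $s'\circ F\in O$ and the signs labelling $v$ take their prescribed values. On the boundary of $\Omega_v$ in $U_a$ we have $s'\circ F\notin O$, so $\tilde g_v\circ F$ is flat there. Therefore $\tilde g_v\circ F$ on $\Omega_v$, extended by zero, is a smooth first integral.

Subtract from $u_a$ the sum of these functions over the sheets of $U_a$. The new $c_{ab}$ is flat over $Z$ on every $W$. The correction is flat over the earlier faces, since $s'\notin O$ on them. This completes the inductive step. After the last face we have $c_{ab}=0$ on every $W$. ∎

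*Proof of Theorem 3.5.* If (a) holds, take for $\beta$ the form $\gamma$ of Lemma 3.6. It has the primitive $0$, so (b) follows.

Suppose that (b) holds. By Lemma 3.7, each fiber has a neighbourhood $V$, open and closed in some $F^{-1}(Q)$, that carries a primitive $u_V$. A bump function on $Q$, pulled back to $V$ and extended by zero, is a first integral. Since $F$ is proper, such functions give a locally finite partition of unity $\chi_V$ by first integrals.

The $\chi_V$ are constant on fibers, so $u=\sum\chi_Vu_V$ is a global primitive of $\beta$. Lemma 3.6 with $\gamma=\beta-du$ gives (a).

For the last statement, compose $h$ with $\Phi$. Conversely, if $h$ is itself symplectic, take $\beta=0$. ∎

## 4 Classification of simple systems

### 4.1 From formal periods to actions

We say that two compatible forms have *the same actions* if their integrals agree over every smooth real 2-chain whose boundary is a combination of loops in regular fibers. The Appendix compares this with the classical notion.

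**Definition 4.1.** A non-degenerate system with normal crossings is *simple* if $\Sigma_J$ is connected for each fiber and each of its hyperbolic or focus-focus walls.

For $n=1$ this means that every fiber has at most one saddle. Toric systems are simple, and so are semitoric systems with at most one focus-focus point on each fiber. Products of simple systems are simple. In particular, the product of two figure-eight singularities is a simple saddle-saddle singularity.

Having only one equilibrium on a fiber does not ensure that the actions suffice.

**Example 4.2.** Take $H_1=y^2-x^2+x^4$ on the plane, with area form $\omega^{(1)}$. Take $H_2=\xi\eta$ on the unit sphere $\xi^2+\eta^2+\zeta^2=1$, with area form $\omega^{(2)}$. Let $M$ be the quotient of $\{|H_1|<1/4,\ |H_2|<1/4\}$ by the free symplectic involution

$$(x,y;\ \xi,\eta,\zeta)\mapsto(-x,-y;\ \eta,\xi,-\zeta).$$

The system $F=(H_1,H_2)$ with $\omega=\omega^{(1)}+\omega^{(2)}$ has normal crossings. The fiber $F^{-1}(0)$ contains a single equilibrium, of saddle-saddle type.

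Let $\kappa(t)=e^{1/t}$ for $t<0$ and $\kappa(t)=0$ for $t\ge 0$. Put

$$k=\operatorname{sign}(x)\,\kappa(H_1),\qquad\theta=\xi\,d\eta-\eta\,d\xi .$$

The function $k$ is smooth, and $k\theta$ descends to $M$. Consider

$$\omega'=\omega+d(k\theta)=\omega^{(1)}+(1+2k\zeta)\,\omega^{(2)}+dk\wedge\theta.$$

This form is compatible with $F$. It is symplectic because its square is $2(1+2k\zeta)\,\omega^{(1)}\wedge\omega^{(2)}$.

Each regular level circle of $H_2$ projects to an arc in the $(\xi,\eta)$-plane, so $\theta$ has zero period on it. Hence $\omega$ and $\omega'$ have the same actions. They also agree to infinite order along $F^{-1}(0)$.

The fibers whose singular set consists of exactly two circles are those over $(t,0)$ with $t<0$. On such a fiber the flow of $H_2$ expands the separatrices of the two circles at the rates $1,1$ for $\omega$, and at the rates $1/(1\pm2\kappa(t))$ for $\omega'$. A first integral whose differential vanishes on these circles generates, on this fiber, a constant multiple of the flow of $H_2$. So the ratio of the two rates is preserved by fiberwise symplectomorphisms. The two systems are therefore not fiberwise symplectomorphic, even as germs along $F^{-1}(0)$.

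### 4.2 Classification by actions

**Theorem 4.3.** *Let $(M,\omega,F)$ be a simple system, and let $\omega_0,\omega_1$ be compatible with $F$. The following conditions are equivalent:*

(a) *$\omega_0$ and $\omega_1$ are v-equivalent;*

(b) *$\omega_0$ and $\omega_1$ have the same actions.*

*In particular, every action-preserving Liouville equivalence from a simple system to another integrable system is fiberwise homotopic to a symplectomorphism.*

Again we start with two lemmas. Let $J$ be a hyperbolic or focus-focus wall of $N$, and put $\Sigma=\Sigma_J$. In a box $U$ centred on $\Sigma$, let $(x,y)$ be the block with wall $J$. The components of $(N\cap U)\setminus\Sigma$ lie either in $\{y=0\}$ or in $\{x=0\}$. We call them *$x$-arms* and *$y$-arms* respectively. There are two of each kind in the hyperbolic case, and one of each in the focus-focus case.

**Lemma 4.4.** *If $\Sigma$ is connected, then in such a box each $x$-arm is joined to some $y$-arm by a path in $N\setminus\Sigma$.*

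*Proof.* For $j\in J$ the function $F_j$ vanishes on $\{xy=0\}$. So on $N\cap U$ its Hamiltonian field moves only this block, by $\dot x=\mu x$, $\dot y=-\mu y$, with a constant $\mu$. Since $A$ is invertible, we can choose $j$ and a sign so that the flow $\varphi^t$ of $\pm F_j$ has $\operatorname{Re}\mu>0$.

The rate $|\operatorname{Re}\mu|$ is locally constant on $\Sigma$, hence constant. So in every box centred on $\Sigma$ each arm is either outgoing or incoming. In the given box the $x$-arms are outgoing.

Let $C$ be the component of $N\setminus\Sigma$ containing the given arm. The points of $\Sigma$ at which $C$ contains an incoming arm form an open and closed set. It remains to show that this set is not empty.

Suppose that it is empty, so that near $\Sigma$ the set $C$ consists of outgoing arms. Let $d$ be the distance to $\Sigma$. There are $T,\rho>0$ such that

$$d(\varphi^{-T}p)\le d(p)/2\qquad\text{for all }p\in C\text{ with }d(p)\le\rho.$$

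The compact set $K=C\cap\{d\ge\rho\}$ is then mapped by $\varphi^T$ into $C\cap\{d>\rho\}$, which is open in $F^{-1}(0)$. Taking $\rho$ small, pick $p_0\in K$ with $d(p_0)=\rho$. Choose a relatively compact open set $D\subset M$ with

$$\varphi^T(K)\subset D,\qquad\overline D\cap F^{-1}(0)\subset K,\qquad p_0\notin\overline D.$$

By compactness, $\varphi^T$ maps $\overline D\cap F^{-1}(Q)$ into $D$ when $Q$ is small. It also maps a neighbourhood of $p_0$ into $D$. So no point near $p_0$ ever returns near $p_0$ under the iterates of $\varphi^T$. This contradicts the Poincaré recurrence theorem on $F^{-1}(Q)$. ∎

**Lemma 4.5.** *In a simple system, a Čech 1-cocycle $c_{ab}$ of first integrals that has zero class on all regular fibers has zero class on every fiber $N$.*

*Proof.* We use induction on the number $m$ of hyperbolic walls of $N$. After refining, $N$ is covered by finitely many boxes $U_a$ centred on $N$, and the $c_{ab}$ are bounded.

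Let $s_k\to0$ be admissible points of one face, such that the class vanishes on the fibers over $s_k$. On these fibers $c_{ab}=t_a-t_b$ with locally constant $t_a$. The number of sheets is finite, so adding a constant on each fiber makes the $t_a$ bounded uniformly in $k$. Passing to a subsequence, we may assume that their values on each sheet converge. By Lemma 3.2 every point of $N$ is a limit of points over the $s_k$, so the relation $c_{ab}=t_a-t_b$ passes to the limit.

If $m=0$, take the $s_k$ off all walls. Each box has one sheet, and the limit constants show that the class on $N$ is zero.

If $m>0$, choose a hyperbolic wall $\{s_j=0\}$ and let $\Sigma$ be its singular set in $N$. Take the $s_k$ on the positive $s_j$-axis, and then on the negative one. The fibers over them have fewer hyperbolic walls, so the inductive hypothesis applies.

A box has two sheets over each half-axis if it is centred on $\Sigma$, and one otherwise. Every point of $(N\cap U_a)\setminus\Sigma$ is in the closure of exactly one sheet on each side. We obtain locally constant functions $t^\pm_a$ on $(N\cap U_a)\setminus\Sigma$ with

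$$t_a^\pm-t_b^\pm=c_{ab}.$$

Thus $w=t_a^+-t_a^-$ is a well-defined locally constant function on $N\setminus\Sigma$.

Consider a box centred on $\Sigma$. Interchanging $+$ and $-$ if necessary, $t^+_a$ comes from constants $a_1,a_2$ on the quadrants $(+,+)$ and $(-,-)$ of the $(x,y)$-plane. Likewise $t_a^-$ comes from constants $b_1,b_2$ on $(+,-)$ and $(-,+)$. On the arm $x>0$ we have $w=a_1-b_1$. On the two $y$-arms the values of $w$ are $a_1-b_2$ and $a_2-b_1$. By Lemma 4.4, either $b_1=b_2$ or $a_1=a_2$.

So one of the two functions, say $t^+_a$, is constant on $(N\cap U_a)\setminus\Sigma$. If another box $U_b$ meets $U_a$ at a point of $\Sigma$, then $t_b^+=t_a^+-c_{ab}$ takes the same value on all four of its arms. Since $\Sigma$ is connected, all the $t_b^+$ are constant. By continuity they satisfy $t_a^+-t_b^+=c_{ab}$ on the whole of $N\cap U_a\cap U_b$. ∎

*Proof of Theorem 4.3.* Lemma 3.6 and Stokes' theorem show that (a) implies (b).

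Assume (b). The form $\omega_0-\omega_1$ vanishes on all cycles, so it equals $d\beta$ for some $\beta$. By (b), the integral of $\beta$ over a combination of loops in regular fibers depends only on its class in $H_1(M;\mathbb R)$. Extend this linear functional to all of $H_1(M;\mathbb R)$ and subtract from $\beta$ a closed form representing it. Now $\beta$ has zero periods on all regular fibers. We check condition (b) of Theorem 3.5.

*Residues.* Work in a box where (1) holds. The circles of a periodic field $Y$ give $f_Y=0$ on regular fibers, and hence everywhere.

Let $i$ be a saddle block with wall $J$. Take $p'$ as in Lemma 2.7, with $F(p')$ on no other wall. Such points are dense in the set where the $i$-th block is zero. In the fiber $N'$ through $p'$, all points outside $\Sigma_J$ are regular. By Lemma 4.4, for a suitable sign of $\delta'$ there is a path from $P(q(p'))$ to $P'(q(p'))$ in $N'\setminus\Sigma_J$.

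The map $F$ is a submersion along this path. So the path extends to a smooth family of paths $\ell_s$ in the levels $F=s$, for $s$ near $F(p')$, running from the image of $P$ to the image of $P'$. For allowed $r$, the corner path closes $\ell_{F(P(r))}$ to a loop in a regular fiber. The integral of $\beta$ over the corner path therefore equals

$$-\int_{\ell_{F(P(r))}}\beta,$$

which is smooth in $r$ near $q(p')$. By Lemma 2.7, $f_i$ is flat on $\{q_i=0\}$.

*Formal periods.* Near a regular fiber, integrating $\beta$ along the tori from a local section gives a primitive. So all $\Pi_\nu$ vanish on regular fibers. Lemma 4.5, applied to the cocycles $\partial^\nu c_{ab}$, shows that they vanish on every fiber.

Theorem 3.5 now gives (a). The last statement follows by applying this to $\omega$ and the pull-back of the other symplectic form. ∎

## 5 Conclusion

Theorem 3.5 solves the symplectic classification problem within a Liouville type for non-degenerate systems with normal crossings, including saddle-saddle singularities of any complexity. Theorem 4.3 confirms the expectation of [2] for simple systems, and Example 4.2 shows that some such hypothesis is needed.

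Three questions are not settled here.

a) We take the smooth Liouville type as given. It can have moduli of its own, as it does for focus-focus fibers with several singular points [3].

b) We prove that the invariants are complete, but describe their possible values only in part.

c) We do not treat tangencies between walls or degenerate singularities. The most natural next step is to add the parabolic orbits of [2, 13] to Theorem 4.3.

## Appendix A. Actions and the space of fibers

The space of fibers of $F$ is the higher-dimensional analogue of the Reeb graph. If a loop moves through a family of regular fibers, the integral of $\omega$ over the cylinder it sweeps is the increment of the corresponding action variable, up to the usual factor $2\pi$. So forms with the same actions induce the same integral affine structure on the regular part of this space.

Chains that cross singular fibers record how the additive constants in the action variables match across the bifurcation diagram. Closed chains record the cohomology class of $\omega$. For $n=1$ all these numbers together amount to the measure on the Reeb graph, which is the invariant used in [11, 12].
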